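\documentclass[reqno]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{exam}{Example}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\dv}{\operatorname{div}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\Dm}{{\mathcal D}_\mu(M)}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}

\begin{document}

\title[Onsager's conjecture for the $H^1$ metric]
{Onsager's conjecture and weak geodesics on diffeomorphism groups with $H^1$ metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 35Q35, 58D05; Secondary 76A05}
\keywords{Averaged Euler equation, Onsager's conjecture, geodesics, convex integration.}

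\begin{abstract}
The averaged Euler (Euler-$\alpha$) equation of Holm, Marsden, and Ratiu is the geodesic equation of the right invariant $H^1$ metric on the group of volume preserving diffeomorphisms, and its smooth solutions conserve the $H^1$ energy. We determine how much regularity this conservation law requires on the flat torus of any dimension $n\ge2$. Energy is conserved if the velocity gradient lies in $L^3$. By contrast, every smooth positive function of time is the energy of a weak solution which is continuous with values in $W^{1,p}$ for all $p<3$, and which has any prescribed modulus of continuity weaker than Lipschitz. This proves, in a stronger form, the Onsager conjecture formulated for this equation by Beekie and Novack. Our solutions have unique particle paths, and we prescribe the final position of every particle. It follows that any two isotopic configurations of the fluid are joined by a weak geodesic of constant speed, and that two such geodesics can coincide for a time and then end in different prescribed configurations. The construction also gives nonuniqueness for the viscous second grade fluid among weak solutions obeying the energy inequality.
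\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Arnold \cite{A} and Ebin and Marsden \cite{EM} identified the motions of an ideal fluid in a container $M$ with the geodesics of the right invariant $L^2$ metric on the group $\Dm$ of volume preserving diffeomorphisms. If the kinetic energy is replaced by
\begin{equation}\label{energy}
E(U)=\int_M\left(|U|^2+\alpha^2|\nabla U|^2\right),\qquad \alpha>0,
\end{equation}
one obtains the model of Holm, Marsden, and Ratiu \cite{HMR} for the mean motion of the fluid. It is the case $\nu=0$ of
\begin{equation}\label{EA}
\begin{array}{c}
\partial_tV+U\cdot\nabla V-\alpha^2[\nabla U]^t\Delta U=-\grad p+\nu\Delta U,\\[2pt]
V=(1-\alpha^2\Delta)U,\qquad \dv U=0.
\end{array}
\end{equation}
For $\nu>0$ this is the equation of a second grade fluid \cite{DF}. Shkoller \cite{S1} developed the geometry of the $H^1$ metric as a basis for Lagrangian stability analysis. He showed that in the Sobolev class $H^s$, $s>\frac n2+1$, a geodesic is determined by its initial velocity, and that every configuration near the identity is the endpoint of a geodesic. These geodesics conserve $E$, and in two dimensions smooth ones exist for all time \cite{S2}.

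Both the metric and the equation make sense for velocities which are merely in $H^1$. It is therefore natural to ask where, between $H^1$ and $H^s$, the conservation of energy breaks down. For the Euler equations, Onsager \cite{O} predicted that the threshold is the H\"older exponent $\frac13$. Conservation above this exponent was proved by Constantin, E, and Titi \cite{CET}. Its failure below was proved by Isett \cite{I}, following the program of De Lellis and Sz\'ekelyhidi \cite{DS}; see \cite{BDSV} for prescribed energy and \cite{GR} for two dimensions.

The closest earlier work on \eqref{EA} is that of Beekie and Novack \cite{BN}. In dimensions two and three they constructed nonconservative weak solutions in $C_tH^\beta_x$ for some $\beta>1$. They conjectured that, in the Besov scale $L^3_tB^s_{3,\infty}$, the threshold for conservation is $s=1$. Conservation for $s>1$ is known \cite{BN,BT}. As far as we know, the other half of the conjecture has remained open.

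A second question is whether any two isotopic configurations can be joined by a geodesic. For the $L^2$ metric, Shnirelman \cite{Sh} showed that a shortest path need not exist, and Brenier \cite{Br} restored existence by allowing particles to split. See \cite{KMS,DHM} for discussions of this two-point problem.

\subsection{Motivation for the exponent $3$}
The $H^1$ metric was designed to weaken the interaction of scales smaller than $\alpha$. The following count shows how far it succeeds.

Equation \eqref{EA} contains a stress which is quadratic in $\nabla U$. Suppose that an approximate solution satisfies $|\nabla U|\le A$ and leaves an error of size $\delta$, measured in $L^1$, in this stress. We cancel the error with shear waves whose gradient has size $A'\gg A$ on a set of measure $\delta/A'^2$. The waves are distorted by $U$ and must be renewed at the rate $A$, which leaves a new error of size
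$$\delta'\approx A\cdot A'\cdot\delta/A'^2=\delta A/A'.$$
Thus $\delta A$ stays roughly constant from one generation of waves to the next; it plays the role of the flux of energy to small scales. The new gradient has $L^p$ norm $(A'^{\,p-2}\delta)^{1/p}$, and these norms are summable when $p<3$. The wavelengths do not enter the count. They may be as short as we please, so the velocity itself is almost Lipschitz.

Three features make this count rigorous. All waves of one generation have the same strength, and only their volume fraction adapts to the local error. Their distortion by the flow is compensated in the amplitudes, since treating it as an error would lower the exponent. Finally, they are attached to disjoint sets of particles, which allows us to undo their displacement exactly.

Several of our tools are borrowed. The inverse divergence and the decomposition of the stress follow \cite{DS}, and phases transported over short time intervals are used as in \cite{BDIS}. Concentrating the waves in order to reduce linear errors goes back to \cite{BV,MS}, and was applied to \eqref{EA} in \cite{BN}. The balance between amplitude and volume is analogous to that in staircase laminates \cite{AFS}, and building blocks whose size adapts to the error appear in \cite{BCK}.

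\subsection{Outline}
We work on the flat torus of dimension $n\ge2$. Our main result is Theorem \ref{main}. It states that a smooth curve in $\Dm$ with constant mean velocity can be uniformly approximated by the flow of a weak solution of \eqref{EA} having exactly the same endpoints and any sufficiently large prescribed energy profile. The velocity belongs to $C_tW^{1,p}_x$ for every $p<3$, and it has any prescribed modulus of continuity weaker than Lipschitz.

Since solutions in $L^3_tW^{1,3}_x$ conserve energy, this identifies the threshold in the Sobolev scale $W^{1,p}$ and in the scale of moduli of continuity. It also proves the conjecture of \cite{BN}. In addition, it solves the two-point problem for weak geodesics of the $H^1$ metric, without any splitting of particles.

In Section 2, we put the equation in stress form and define weak geodesics. Section 3 contains the conservation law. In Section 4, we construct the waves and carry out one step of the iteration. In Section 5, we prove the main theorem and draw its consequences for Lagrangian stability.

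\section{Functional-Analytic Setting}

\subsection{Preliminaries}
Let $M={\mathbb R}^n/{\mathbb Z}^n$ with $n\ge2$, and fix $\alpha>0$ and $\nu\ge0$. Time ranges over $[0,1]$. Elements of $\Dm$ are smooth, $e$ is the identity, and $T\eta$ is the Jacobian matrix of $\eta$. Our conventions are
$$(\nabla U)_{ij}=\partial_jU_i,\qquad (a\otimes k)_{ij}=a_ik_j,\qquad (\dv R)_i=\partial_jR_{ij}.$$
Matrices carry the Euclidean norm, and ${\mathcal S}_0$ is the space of symmetric traceless matrices. We write $P_e$ for the orthogonal projection onto divergence free fields.

For a vector field $f$, let $z=\Delta^{-1}(f-\int f)$ and set
$$\cR f=\nabla z+[\nabla z]^t-\frac{\dv z}{n-1}\,I-\frac{n-2}{n-1}\nabla^2\Delta^{-1}\dv z .$$
Then $\cR f$ takes values in ${\mathcal S}_0$ and $\dv\cR f=f-\int f$. The operator $\cR$ is pseudodifferential of order $-1$, and so is its commutator with $U\cdot\nabla$ for any smooth $U$. Operators of order $-1$ map the Bessel potential space $H^{s,r}$ to $H^{s+1,r}$ for $1<r<\infty$; see \cite{T}.

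By a \emph{modulus weaker than Lipschitz} we mean a continuous nondecreasing function $\varpi:(0,\infty)\to(0,\infty)$ such that $\varpi(r)/r\to\infty$ as $r\to0$. We set
$$\|U\|_\varpi=\sup_x|U(x)|+\sup_{x\ne y}\frac{|U(x)-U(y)|}{\varpi(\operatorname{dist}(x,y))}.$$

\subsection{The stress}
For a divergence free field $U$, put $L=\nabla U$, $S=L+L^t$, and $D_t=\partial_t+U\cdot\nabla$. Define
\begin{align}
\Sigma(U)&=D_tS+L^tL-LL^t+\nu\alpha^{-2}S,\label{stress}\\
\cF(U)&=\partial_tU+\dv(U\otimes U)-\alpha^2\dv\Sigma(U).\nonumber
\end{align}
The stress $\Sigma(U)$ takes values in ${\mathcal S}_0$. For smooth $U$ we have
\begin{align*}
(\dv D_tS)_i&=D_t\Delta U_i+\partial_jU_k\,\partial_j\partial_kU_i+\tfrac12\partial_i\operatorname{Tr}L^2,\\
(\dv L^tL)_i&=\partial_iU_k\,\Delta U_k+\tfrac12\partial_i|L|^2,\\
(\dv LL^t)_i&=\partial_jU_k\,\partial_j\partial_kU_i .
\end{align*}
Hence \eqref{EA} says precisely that $\cF(U)$ is a gradient.

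\subsection{Weak geodesics}
Writing $U\cdot\nabla S=\partial_k(U_kS)$, we see that $\cF$ extends continuously to a map from divergence free fields in $L^2(0,1;H^1)$ to distributions. Such a field is a \emph{weak solution} of \eqref{EA} if $\langle\cF(U),\varphi\rangle=0$ for all smooth divergence free $\varphi$ with compact support in $(0,1)\times M$. By density, any weak formulation which is continuous on $L^2(0,1;H^1)$ and agrees with \eqref{EA} on smooth fields gives the same notion.

Suppose that $U$ is also continuous, and log-Lipschitz in space uniformly in time. By Osgood's theorem it has a unique flow $\eta(t)$ with $\eta(0)=e$, consisting of volume preserving homeomorphisms. If $\nu=0$, we call $\eta$ a \emph{weak geodesic}. Its speed is $E(U(t))^{1/2}$.

\begin{rem}
Weak geodesics are critical points of the action $\frac12\int_0^1E(U)\,dt$ under composition on the left with smooth curves in $\Dm$ equal to $e$ near $t=0$ and $t=1$. Indeed, after a change of variables, the first variation in the direction $\varphi$ is a continuous function of $U\in L^2(0,1;H^1)$, and for smooth $U$ it equals $-\langle\cF(U),\varphi\rangle$.
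\end{rem}

\section{Conservation of the $H^1$ energy}
The next result is a slight sharpening of the criteria in \cite{BN,BT}. We include its short proof because the main theorem shows that it is optimal.

\begin{thm}\label{rigid}
If $U\in L^3(0,1;W^{1,3})$ is a weak solution of \eqref{EA}, then, in the sense of distributions on $(0,1)$,
$$\frac{d}{dt}E(U)+2\nu\|\nabla U\|_{L^2}^2=0 .$$
\end{thm}

\begin{proof}
Let a superscript $\epsilon$ denote mollification in space. The commutator lemma \cite[Lemma II.1]{DL} states that
$$c_\epsilon=\partial_k(U_kS)^\epsilon-U\cdot\nabla S^\epsilon$$
tends to zero in $L^{3/2}(M)$ when $U\in W^{1,3}$ and $S\in L^3$, with norm at most $C\|\nabla U\|_{L^3}\|S\|_{L^3}$. By dominated convergence, $c_\epsilon\to0$ in $L^{3/2}((0,1)\times M)$.

The mollified equation shows that $U^\epsilon$ is absolutely continuous in time with values in every $H^m$. We pair that equation with $U^\epsilon$. Using $\int|S^\epsilon|^2=2\int|\nabla U^\epsilon|^2$ and $\int(U\cdot\nabla S^\epsilon):S^\epsilon=0$, we obtain
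$$\frac12\frac d{dt}E(U^\epsilon)+\nu\|\nabla U^\epsilon\|^2_{L^2}
=\int(U\otimes U)^\epsilon:\nabla U^\epsilon
-\frac{\alpha^2}2\int\left[c_\epsilon+(L^tL-LL^t)^\epsilon\right]:S^\epsilon .$$
The right side converges in $L^1(0,1)$ to
$$\int(U\otimes U):\nabla U-\frac{\alpha^2}{2}\int(L^tL-LL^t):S .$$
The first integral vanishes because $\dv U=0$. The second integrand equals $2\operatorname{Tr}(L^tL^2-LL^tL)=0$.
\end{proof}

\section{Approximate solutions and shear waves}
An \emph{approximate solution} is a smooth pair $(U,R)$ on $[0,1]\times M$ such that $\dv U=0$, $R$ takes values in ${\mathcal S}_0$, and
$$\cF(U)-\alpha^2\dv R\quad\text{is a gradient at each time.}$$

Throughout this section $\eta$ is the flow of $U$, and $x$ is a particle label. A function of $(t,x)$ is also regarded as a function of $t$ and the position $\eta(t)(x)$. Then $D_t$ is the time derivative at fixed $x$, while $\nabla$ and $\dv$ refer to the position. Integrals over $M$ are the same in the two variables.

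\subsection{A single wave}
Fix $H\in C_c^\infty((0,1))$ with $\int(H'')^2=1$, extended by zero. For $0<\theta\le1$, let $H_\theta$ be the function of period $1/\theta$ which equals $H$ on $[0,1/\theta]$, and put $h_\theta=H_\theta''$. The mean of $h_\theta$ is $0$ and the mean of $h_\theta^2$ is $\theta$. The size of $h_\theta$ does not depend on $\theta$.

A wave is specified by the following data: an open cube $Q\subset M$ of side at most $\frac12$, a cutoff $\psi\in C_c^\infty(Q)$, nonzero orthogonal vectors $a_0,k_0$, a volume fraction $\theta$, an amplitude $b\in C^\infty([0,1])$, and a frequency $\lambda$. With $\phi=k_0\cdot x$ on $Q$, define
\begin{equation}\label{wave}
W(x)=\frac{\dv_x\left[\psi H_\theta(\lambda\phi)(a_0\otimes k_0-k_0\otimes a_0)\right]}{\lambda^2|k_0|^2},
\qquad w=b\;T\eta\,W .
\end{equation}
The field $W$ is divergence free in $x$, so its push-forward $w$ is divergence free. Also $\int w=0$, as one sees by lifting $\eta|_Q$ to ${\mathbb R}^n$ and integrating by parts. Let
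$$a=T\eta\,a_0,\qquad k=([T\eta]^{-1})^tk_0=\nabla\phi,$$
so that $a\cdot k=0$. Finally, set
\begin{align*}
\ell&=b\,\psi\,h_\theta(\lambda\phi)\,a\otimes k,\\
\Pi(a,k)&=|a|^2k\otimes k-|k|^2a\otimes a,\\
\cL\ell&=(D_t+\nu\alpha^{-2})(\ell+\ell^t)+L^t\ell+\ell^tL-L\ell^t-\ell L^t,\\
Z&=\theta b^2\psi^2\,\Pi(a,k)+\cL\ell .
\end{align*}
Both terms of $Z$ take values in ${\mathcal S}_0$.

We shall add many waves one after another, so we allow the wave to be added to a second approximate solution which agrees with $U$ where the wave lives.

\begin{lemma}\label{one}
Let $(\hat U,\hat R)$ be an approximate solution such that $\hat U=U$ near
$$\{(t,\eta(t)(x)):t\in\operatorname{supp}b,\ x\in\operatorname{supp}\psi\}.$$
There is a tensor $R_\lambda$, equal to $\hat R$ for $t\notin\operatorname{supp}b$, such that $(\hat U+w,R_\lambda)$ is an approximate solution with the following properties. Write $\hat D=\partial_t+\hat U\cdot\nabla$ and $D_\lambda=\hat D+w\cdot\nabla$. As $\lambda\to\infty$ with the other data fixed:
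\begin{itemize}
\item[i)] the quantities $w$, $\ \nabla w-\ell$, $\ R_\lambda-\hat R+Z$, and
$$D_\lambda\nabla(\hat U+w)-\hat D\nabla\hat U-D_t\ell$$
tend to zero uniformly;
\item[ii)] $D_\lambda R_\lambda-\hat D\hat R+D_tZ\to0$ in $C([0,1];L^1)$;
\item[iii)] $E(\hat U+w)-E(\hat U)\to\alpha^2\theta b^2\int\psi^2|a|^2|k|^2$ in $C^1([0,1])$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\cO_m$ be the class of finite sums of terms $\lambda^{-i}B\,G(\lambda\phi)$ with $i\ge m$. Here $G$ is smooth of period $1/\theta$, and $B$ is smooth and supported in the set in the statement. Neither depends on $\lambda$. On these terms $\hat D=D_t$. Since $D_t\phi=0$, the operator $D_t$ preserves $\cO_m$, while $\nabla$ maps $\cO_m$ to $\cO_{m-1}$.

By \eqref{wave},
$$w=\lambda^{-1}b\,\psi H_\theta'(\lambda\phi)\,a+\cO_2,\qquad \nabla w=\ell+\cO_1 .$$
As $a\cdot k=0$, we have $w\cdot\nabla\phi\in\cO_2$, and therefore
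\begin{equation}\label{gain}
w\cdot\nabla:\cO_m\to\cO_{m+1}.
\end{equation}
This gives all the statements in i) except the one about $R_\lambda$.

By \eqref{gain}, the terms $w\cdot\nabla S$ and $w\cdot\nabla(\nabla w+[\nabla w]^t)$ which arise when we expand \eqref{stress} belong to $\cO_1$. Moreover
$$\ell^t\ell-\ell\ell^t=b^2\psi^2h_\theta^2(\lambda\phi)\,\Pi(a,k).$$
Put $G=h_\theta^2-\theta$, which has mean zero. Then
$$\Sigma(\hat U+w)-\Sigma(\hat U)=Z+G(\lambda\phi)\,b^2\psi^2\,\Pi(a,k)+Y,\qquad Y\in\cO_1,$$
and $Y$ takes values in ${\mathcal S}_0$ because all the other terms do.

The tensor $\Theta=b^2\psi^2\left(\Pi(a,k)-|a|^2|k|^2I\right)$ annihilates $k=\nabla\phi$. Hence the divergence of the middle term above differs by a gradient from
$$\dv\left(G(\lambda\phi)\Theta\right)=G(\lambda\phi)\dv\Theta .$$
Define
\begin{align*}
f&=\alpha^{-2}\left(D_tw+w\cdot\nabla U+w\cdot\nabla w\right)-G(\lambda\phi)\dv\Theta,\\
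R_\lambda&=\hat R-Z-Y+\cR f .
\end{align*}
We have $\int f=0$, since $\int\partial_tw=0$ and the other terms are divergences. Thus $(\hat U+w,R_\lambda)$ is an approximate solution.

Both $f$ and $\hat Df$ have the form $G(\lambda\phi)B+\cO_1$. If $G_1$ is a periodic primitive of $G$, then
$$G(\lambda\phi)B=\lambda^{-1}\dv\left(G_1(\lambda\phi)\,|k|^{-2}B\otimes k\right)+\cO_1 .$$
Fix $2n<r<\infty$. Uniformly in $t$, the fields $f$ and $\hat Df$ are bounded in $L^r$ and are $O(\lambda^{-1})$ in $H^{-1,r}$. By interpolation they tend to zero in $H^{-1/2,r}$. Since $H^{1/2,r}\subset C^0$, it follows that
$$\cR f\qquad\text{and}\qquad \hat D\cR f=\cR\hat Df+[\hat U\cdot\nabla,\cR]f$$
tend to zero uniformly. This completes i).

Next,
$$D_\lambda R_\lambda-\hat D\hat R+D_tZ
=w\cdot\nabla\hat R-w\cdot\nabla Z-D_\lambda Y+\hat D\cR f+w\cdot\nabla\cR f .$$
The first three terms on the right are $O(\lambda^{-1})$, by \eqref{gain} and $Z\in\cO_0$. The fourth has just been treated. The last has $L^1$ norm at most $C\|w\|_{L^\infty}\|f\|_{L^2}=O(\lambda^{-1})$. This proves ii).

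Finally, $E(\hat U+w)-E(\hat U)$ is the integral of $\alpha^2(2L:\ell+|\ell|^2)+\cO_1$. In the label $x$ the phase is linear and independent of $t$. One integration by parts therefore replaces $h_\theta$ and $h_\theta^2$ by their means, with an error $O(\lambda^{-1})$. The same holds after differentiating in $t$, which proves iii).
\end{proof}

\subsection{Decomposition of the stress}
The following lemma allows for a deformation $F$ of the waves, and it fixes their energy together with their stress.

\begin{lemma}\label{geom}
There are orthonormal pairs $(a_i,k_i)$, $1\le i\le N$, a number $0<r_0\le\frac14$, and smooth functions $\gamma_i(F,Y)$ with values in $[(2N)^{-1/2},1]$, all depending only on $n$, with the following property. If $|F-I|\le r_0$, $Y\in{\mathcal S}_0$, and $|Y|\le r_0$, then
$$\sum_i\gamma_i^2\,\Pi\left(Fa_i,(F^{-1})^tk_i\right)=Y,\qquad
\sum_i\gamma_i^2\,|Fa_i|^2\,|(F^{-1})^tk_i|^2=1 .$$
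\end{lemma}

\begin{proof}
For $l<m$ take the pairs $(e_l,e_m)$ and $\left((e_l+e_m)/\sqrt2,(e_l-e_m)/\sqrt2\right)$, each in both orders. The tensors $\Pi(a_i,k_i)$ span ${\mathcal S}_0$, and they change sign when the order is reversed.

Regard the left sides of the two identities as a linear function $\Gamma_F:{\mathbb R}^N\to{\mathcal S}_0\times{\mathbb R}$ of $y=(\gamma_i^2)$. Then $\Gamma_I$ is onto, and it sends $y^0=(1/N,\dots,1/N)$ to $(0,1)$. For $(F,Y)$ near $(I,0)$, the vector
$$y=y^0+\Gamma_F^t(\Gamma_F\Gamma_F^t)^{-1}\left((Y,1)-\Gamma_Fy^0\right)$$
is smooth in $(F,Y)$, is close to $y^0$, and solves $\Gamma_Fy=(Y,1)$. Take $\gamma_i=\sqrt{y_i}$.
\end{proof}

\subsection{The iteration}
Put $m_0=r_0^{-1}+3$. Let $m_1\ge m_0+2$ and $\delta_0>0$ be given. For constants $C_1$ and $K$, set
\begin{equation}\label{param}
A_q=K^{(q+2)^2}\quad(q\ge-1),\qquad
\delta_{q+1}=C_1\,\delta_q\,\frac{A_{q-1}}{A_q}\quad(q\ge0).
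\end{equation}
The ratios $A_q/A_{q-1}=K^{2q+3}$ increase with $q$.

Given a smooth energy profile $\cE(t)$, let $g=\alpha^{-2}(\cE-E(U))$ be the energy gap. We say that an approximate solution $(U,R)$ has \emph{level $q$} if, at all times,
\begin{gather}
|\nabla U|\le A_q,\qquad |D_t\nabla U|\le A_q^2,\qquad |R|\le A_q^2,\label{H1}\\
\|R\|_{L^1}\le\delta_q,\qquad \|D_tR\|_{L^1}\le A_{q-1}\delta_q,\label{H2}\\
m_0\delta_q\le g\le m_1\delta_q,\qquad |\dot g|\le A_{q-1}\delta_q .\label{H3}
\end{gather}
No higher spatial derivative appears in these conditions.

\begin{prop}\label{step}
There is $C_1=C_1(n,m_1)$ such that the following holds for all $K$ sufficiently large in terms of $n$, $m_1$, $\delta_0$, and $\nu\alpha^{-2}$. If $(U,R)$ has level $q$ and $\epsilon>0$, then there is an approximate solution $(U',R')$ of level $q+1$ such that, at all times,
\begin{equation}\label{incr}
|U'-U|\le\epsilon,\qquad |\nabla(U'-U)|\le A_{q+1},\qquad
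\|\nabla(U'-U)\|^2_{L^2}\le C_1\delta_q .
\end{equation}
The flows of $U'$ and $U$ coincide at time $1$.

If two such triples $(U,R,\cE)$ agree on $[0,t_*]$, then the corresponding pairs $(U',R')$ can be chosen to agree for $0\le t\le t_*-2/A_q$.
\end{prop}

\begin{proof}
The letter $C$ denotes constants depending only on $n$ and $m_1$, and in particular not on $C_1$, $K$, or $q$. We take $K$ so large that $\delta_0\le A_0^2$, $\nu\alpha^{-2}\le A_0$, and $(m_0+1)\delta_{q+1}\le\delta_q$ for all $q$.

\emph{Step 1: the volume fractions.}
Fix $0<\epsilon_0\le1$ with $\sqrt n\,(\exp\epsilon_0-1)\le r_0$. Let $J=\lceil A_q/\epsilon_0\rceil$, $\tau=1/J$, and $t_j=j\tau$ for $0\le j\le J$. Choose smooth functions $\chi_j\ge0$, supported in $|t-t_j|\le\frac34\tau$, such that $\sum_j\chi_j^2=1$ on $[0,1]$ and $|\partial_t^m\chi_j|\le CA_q^m$ for $m\le2$. Then $\chi_j=1$ for $|t-t_j|\le\frac14\tau$.

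Divide $M$ into equal cubes $Q$ of labels, with centers $x_Q$ and small side $d$. Below, $o(1)$ denotes a quantity which tends to zero with $d$, uniformly in $t$ and in the later choices of cutoffs and frequencies. Put
$$F_{jQ}(t)=T\eta(t)(x_Q)\,[T\eta(t_j)(x_Q)]^{-1},\qquad
R_{jQ}=R\left(t_j,\eta(t_j)(x_Q)\right).$$
We have $\dot F_{jQ}=LF_{jQ}$ along the path of $x_Q$. By \eqref{H1}, for $|t-t_j|\le\tau$,
$$|F_{jQ}-I|\le r_0,\qquad |\dot F_{jQ}|\le CA_q,\qquad |\ddot F_{jQ}|\le CA_q^2 .$$

Define $\rho_{jQ}=r_0^{-1}|R_{jQ}|+\beta_j$, where the number $\beta_j$ is determined by
\begin{equation}\label{mass}
\sum_Q|Q|\,\rho_{jQ}=g(t_j)-(m_0+1)\delta_{q+1}.
\end{equation}
The right side lies between $(m_0-1)\delta_q$ and $m_1\delta_q$. For small $d$, \eqref{H2} gives
$$r_0^{-1}\sum_Q|Q||R_{jQ}|\le r_0^{-1}\delta_q+o(1)\le(m_0-2)\delta_q .$$
Hence $\delta_q\le\beta_j\le m_1\delta_q$. It follows that $|R_{jQ}|\le r_0\rho_{jQ}$ and $0<\rho_{jQ}\le CA_q^2$.

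All waves will have the strength $\kappa=A_{q+1}/(8\max|H''|)$. Their volume fractions are
$$\theta_{jQ}=\rho_{jQ}/\kappa^2\le\theta_*:=CA_q^2/A_{q+1}^2,$$
and $\theta_*\le1$ for large $K$.

\emph{Step 2: the amplitudes.}
For each $(j,Q,i)$ let
$$c(t)=\chi_j(t)\,\gamma_i\left(F_{jQ}(t),R_{jQ}/\rho_{jQ}\right),\qquad
\vartheta(t)=2\pi\int_0^tc\Big/\int_0^1c .$$
We attach two waves to $(j,Q,i)$. Their amplitudes are
$$b=\kappa c\cos\vartheta\qquad\text{and}\qquad b=\kappa c\sin\vartheta .$$
Both have the cube $Q$, the volume fraction $\theta_{jQ}$, and the vectors
$$a_0=[T\eta(t_j)(x_Q)]^{-1}a_i,\qquad k_0=[T\eta(t_j)(x_Q)]^tk_i .$$
We index all the waves by $\sigma$. Since $\int_0^1c\ge\tau/C$ and $c\,dt$ is a constant multiple of $d\vartheta$,
\begin{equation}\label{amp}
\int_0^1b_\sigma\,dt=0,\qquad |b_\sigma|\le\kappa,\qquad
|\partial_t^mb_\sigma|\le C\kappa A_q^m\quad(m\le2).
\end{equation}

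At $x_Q$, the transported vectors of the wave $\sigma$ are $a_\sigma=F_{jQ}a_i$ and $k_\sigma=(F_{jQ}^{-1})^tk_i$. On $Q$ they differ from these values by $o(1)$, together with two time derivatives. Thus, for small $d$ and $|t-t_j|\le\tau$,
\begin{equation}\label{vec}
|a_\sigma|,\,|k_\sigma|\le2,\qquad |D_t^ma_\sigma|+|D_t^mk_\sigma|\le CA_q^m\quad(m\le2).
\end{equation}
Write $\Pi_\sigma=\Pi(a_\sigma,k_\sigma)$. Summing over the $2N$ waves attached to $(j,Q)$ and using Lemma \ref{geom}, we obtain the exact identities
\begin{equation}\label{exact}
\begin{aligned}
\sum_\sigma\theta_\sigma b_\sigma^2\,\Pi_\sigma(t,x_Q)&=\chi_j^2R_{jQ},\\
\sum_\sigma\theta_\sigma b_\sigma^2\,(|a_\sigma|^2|k_\sigma|^2)(t,x_Q)&=\chi_j^2\rho_{jQ}.
\end{aligned}
\end{equation}
We now fix $d$ so small that every $o(1)$ below is at most $\delta_qA_{q-1}/A_q$.

\emph{Step 3: cutoffs and frequencies.}
Order the waves so that $j$ is nondecreasing, and add them one at a time. For a wave $\sigma$ attached to $(j,Q)$, let
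$$P_\sigma=\{x\in\overline Q:\lambda_\sigma k_0\cdot x\in[0,1]+\theta_\sigma^{-1}{\mathbb Z}\}.$$
This closed set contains the supports of $W_\sigma$ and $\ell_\sigma$. We take $\lambda_\sigma$ so large that $|P_\sigma|\le2\theta_\sigma|Q|$.

When we come to the wave $\sigma$, at most $4N$ earlier waves $\sigma'$ are attached to $(j-1,Q)$ or $(j,Q)$. Before choosing $\lambda_\sigma$, we choose $\psi_\sigma\in C_c^\infty(Q)$ with $0\le\psi_\sigma\le1$ and with support disjoint from their sets $P_{\sigma'}$. We can do this so that
\begin{equation}\label{cut}
|\{x\in Q:\psi_\sigma(x)\ne1\}|\le(8N+1)\,\theta_*|Q| .
\end{equation}
Every other earlier wave lives in another cube or in a disjoint time interval. Hence Lemma \ref{one} applies, with $\hat U$ equal to $U$ plus the earlier waves.

After finitely many applications we obtain an approximate solution $(U',R')$ with $U'=U+\sum_\sigma w_\sigma$. Let $D'=\partial_t+U'\cdot\nabla$. By taking each frequency large enough in turn, we arrange that $|U'-U|\le\epsilon$ and that
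\begin{equation}\label{sum}
\begin{aligned}
\nabla U'&\approx\nabla U+\textstyle\sum\ell_\sigma,&\quad
D'\nabla U'&\approx D_t\nabla U+\textstyle\sum D_t\ell_\sigma,\\
R'&\approx R-\textstyle\sum Z_\sigma,&
D'R'&\approx D_tR-\textstyle\sum D_tZ_\sigma,
\end{aligned}
\end{equation}
and that the new gap satisfies
\begin{equation}\label{gap}
g'\approx g-\sum_\sigma\theta_\sigma b_\sigma^2\int\psi_\sigma^2|a_\sigma|^2|k_\sigma|^2 .
\end{equation}
The errors are measured in $C([0,1];L^1)$ for $D'R'$, in $C^1([0,1])$ for $g'$, and in the supremum norm otherwise. They are as small as we wish, and we absorb them in the estimates that follow.

\emph{Step 4: pointwise bounds.}
At any time at most two of the $\chi_j$ are nonzero, and the corresponding waves have disjoint supports. By \eqref{mass}, these supports have total measure at most $C\delta_q/\kappa^2$. From \eqref{H1}, \eqref{amp}, and \eqref{vec},
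\begin{equation}\label{point}
|\ell_\sigma|\le\tfrac12A_{q+1},\qquad
|D_t\ell_\sigma|+|\cL\ell_\sigma|\le C\kappa A_q,\qquad
|D_t\cL\ell_\sigma|\le C\kappa A_q^2 .
\end{equation}
Here we used that $\psi_\sigma$ and the phase are constant along the flow of $U$. The last two bounds in \eqref{incr} follow once $C_1\ge C$.

Also $\theta_\sigma b_\sigma^2\le\rho_{jQ}\le CA_q^2$. Hence \eqref{sum} gives
$$|\nabla U'|\le2A_q+\tfrac12A_{q+1},\qquad |D'\nabla U'|+|R'|\le CA_qA_{q+1}.$$
For large $K$ this is \eqref{H1} at level $q+1$.

\emph{Step 5: the new stress.}
Write
$$[X]=\max_t\left(\|X\|_{L^1}+A_q^{-1}\|D_tX\|_{L^1}\right).$$
By \eqref{exact}, $R-\sum Z_\sigma=X_1+X_2-\sum\cL\ell_\sigma$, where for $x\in Q$
\begin{align*}
X_1&=\sum_j\chi_j^2\,(R-R_{jQ}),\\
X_2&=\sum_{\sigma\text{ in }Q}\theta_\sigma b_\sigma^2\left(\Pi_\sigma(t,x_Q)-\psi_\sigma^2\,\Pi_\sigma(t,x)\right).
\end{align*}

For $|t-t_j|\le\tau$, we integrate $D_tR$ along particle paths and use \eqref{H2} to get
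$$\sum_Q\int_Q|R-R_{jQ}|\,dx\le\tau A_{q-1}\delta_q+o(1).$$
Since $D_tX_1=D_tR+\sum_j\partial_t(\chi_j^2)(R-R_{jQ})$, this yields
$$[X_1]\le C\delta_qA_{q-1}/A_q .$$

In $X_2$, replacing $\Pi_\sigma(t,x)$ by $\Pi_\sigma(t,x_Q)$ costs $o(1)$. What remains is supported in the sets \eqref{cut}. There it is bounded by $C\rho_{jQ}$, and its material derivative by $CA_q\rho_{jQ}$. By \eqref{mass},
$$[X_2]\le C\theta_*\delta_q+o(1).$$

Finally, \eqref{point} and the bound on the measure of the supports give
$$\left[\textstyle\sum\cL\ell_\sigma\right]\le C\kappa A_q\cdot\delta_q/\kappa^2\le C\delta_qA_q/A_{q+1}.$$
Both $\theta_*$ and $A_q/A_{q+1}$ are at most $CA_{q-1}/A_q$. We conclude from \eqref{sum} that
$$\|R'\|_{L^1}+A_q^{-1}\|D'R'\|_{L^1}\le C\delta_qA_{q-1}/A_q .$$
If $C_1\ge C$, this is \eqref{H2} at level $q+1$.

\emph{Step 6: the new energy gap.}
By \eqref{mass}, \eqref{exact}, and \eqref{gap},
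$$g'-(m_0+1)\delta_{q+1}\approx\sum_j\chi_j^2\,(g-g(t_j))+X_3 .$$
Here $X_3$ is the integral over $M$ of the expression $X_2$ with $|a_\sigma|^2|k_\sigma|^2$ in place of $\Pi_\sigma$. It obeys the same estimate as $X_2$. The sum over $j$ is estimated as $X_1$ was, using the bound on $\dot g$ in \eqref{H3}. Therefore
$$|g'-(m_0+1)\delta_{q+1}|+A_q^{-1}|\dot g'|\le C\delta_qA_{q-1}/A_q .$$
If $C_1\ge C$, the right side is at most $\delta_{q+1}$, and \eqref{H3} holds at level $q+1$. We fix $C_1$ to be the largest of the constants required in Steps 4--6, and then choose $K$.

\emph{Step 7: the flow.}
By \eqref{wave}, the flow of $U'$ is $\eta(t)\circ\zeta(t)$, where $\zeta$ is the flow of $\sum b_\sigma(t)W_\sigma$. Let $B_\sigma(t)=\int_0^tb_\sigma$. By \eqref{amp}, $B_\sigma$ vanishes at $t=0$, at $t=1$, and for $|t-t_j|\ge\frac34\tau$.

On $[t_j,t_{j+1}]$, only the waves with time index $j$ or $j+1$ have $B_\sigma\not\equiv0$, and their fields $W_\sigma$ have disjoint supports. Hence $\zeta(t)$ is the composition of the time $B_\sigma(t)$ maps of these fields. In particular $\zeta(1)=e$.

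\emph{Step 8: locality in time.}
Suppose that two triples agree on $[0,t_*]$. Use the same $d$ for both. The waves with $t_j\le t_*-\tau$ then have the same data in the two constructions, and we give them the same cutoffs and the same sufficiently large frequencies. The remaining waves change neither the velocity nor the stress for $t\le t_*-2\tau$. Since $\tau\le1/A_q$, the proof is complete.
\end{proof}

\section{Flexibility and Lagrangian stability}

\subsection{Prescribed energy and endpoints}
Call a smooth curve $\bar\eta:[0,1]\to\Dm$ \emph{admissible} if $\bar\eta(0)=e$ and its Eulerian velocity $\bar U$ has a mean value independent of time. This condition is conservation of momentum, which every solution of \eqref{EA} satisfies. Put
$$E_*(\bar\eta)=m_0\max_t\|\cR P_e\cF(\bar U)\|_{L^1}.$$
This number vanishes if $\bar U$ solves \eqref{EA}.

\begin{thm}\label{main}
Let $n\ge2$, $\alpha>0$, and $\nu\ge0$. Let $\bar\eta$ be admissible, and let $\cE\in C^\infty([0,1])$ satisfy
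\begin{equation}\label{large}
\cE(t)>E(\bar U(t))+E_*(\bar\eta)\qquad\text{for all }t .
\end{equation}
For every modulus $\varpi$ weaker than Lipschitz and every $\epsilon>0$, there is a weak solution $U$ of \eqref{EA} such that:
\begin{itemize}
\item[i)] $U\in C([0,1];W^{1,p})$ for every $p<3$;
\item[ii)] $U$ is continuous, is log-Lipschitz in space uniformly in time, and satisfies $\sup_t\|U-\bar U\|_\varpi\le\epsilon$;
\item[iii)] $E(U(t))=\cE(t)$ for all $t$;
\item[iv)] the flow $\eta$ of $U$ stays within distance $\epsilon$ of $\bar\eta$, and $\eta(1)=\bar\eta(1)$.
\end{itemize}
Suppose that two pairs $(\bar\eta,\cE)$ agree on $[0,t_*]$, and that both satisfy \eqref{large} with the larger of their two numbers $E_*$. Then the two solutions can be chosen to agree on $[0,t_*-\epsilon]$.
\end{thm}

\begin{proof}
Replacing $\varpi$ by its minimum with $r\log(2+1/r)$, we may assume that it is at least as strong as the log-Lipschitz modulus.

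By admissibility $\cF(\bar U)$ has mean zero, so
$$U_0=\bar U,\qquad R_0=\alpha^{-2}\cR P_e\cF(\bar U)$$
is an approximate solution. By \eqref{large}, there is $\delta_0>0$ such that $\|R_0\|_{L^1}\le\delta_0$ and $m_0\delta_0\le g$ at all times. Choose $m_1\ge m_0+2$ with $g\le m_1\delta_0$. The remaining conditions in \eqref{H1}--\eqref{H3} hold at $q=0$ when $K$ is large. Proposition \ref{step} now gives approximate solutions $(U_q,R_q)$ of every level $q$, with $|U_{q+1}-U_q|\le\epsilon_q$ for numbers $\epsilon_q>0$ of our choice.

By \eqref{param}, $\delta_q=C_1^q\delta_0K/A_{q-1}$. For $2\le p<3$, \eqref{incr} gives
$$\|\nabla(U_{q+1}-U_q)\|_{L^p}^p\le C_1A_{q+1}^{p-2}\delta_q
=C_1^{q+1}\delta_0\,K^{1+(p-2)(q+3)^2-(q+1)^2}.$$
The coefficient of $q^2$ in the exponent is $p-3<0$, so these norms are summable. Next,
$$\|U_{q+1}-U_q\|_\varpi\le\epsilon_q+\sup_{r>0}\frac{\min(2\epsilon_q,A_{q+1}r)}{\varpi(r)} .$$
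The right side tends to zero with $\epsilon_q$, because $\varpi(r)/r\to\infty$. We choose $\epsilon_q$ so that it is at most $2^{-q-1}\epsilon$.

Thus $U_q$ converges to a field $U$ satisfying i) and ii). Since $U_q\to U$ in $C([0,1];H^1)$ and $R_q\to0$ in $C([0,1];L^1)$, the limit is a weak solution. The gaps tend to zero by \eqref{H3}, which gives iii).

Because $U$ is log-Lipschitz and $U_q\to U$ uniformly, Osgood's lemma shows that the flows of the $U_q$ converge uniformly to $\eta$. Each of them equals $\bar\eta(1)$ at time $1$, and so does $\eta$. By Gronwall's inequality, the distance from $\eta$ to $\bar\eta$ is at most $\epsilon\exp(\sup|\nabla\bar U|)$. Starting with a smaller $\epsilon$ gives iv).

For the last assertion, use the same $\delta_0$, $m_1$, and $K$ for both pairs. Take $K$ so large that $\sum_{q\ge0}2/A_q\le\epsilon$, and apply the last part of Proposition \ref{step} at each level.
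\end{proof}

Together with Theorem \ref{rigid}, the choice $\bar\eta\equiv e$ settles Onsager's conjecture for the averaged Euler equation.

\begin{cor}\label{ons}
Let $n\ge2$ and $\nu=0$. Weak solutions in $L^3(0,1;W^{1,3})$ conserve $E$. This includes Lipschitz solutions and solutions in $L^3(0,1;B^s_{3,\infty})$ with $s>1$.

On the other hand, let $\varpi$ be any modulus weaker than Lipschitz. Every smooth positive function on $[0,1]$ is the energy of a weak solution $U$ such that $\sup_t\|U\|_\varpi<\infty$ and
$$U\in\bigcap_{p<3}C([0,1];W^{1,p})\ \cap\ \bigcap_{s<1}C([0,1];B^s_{3,\infty}).$$
\end{cor}

\begin{proof}
Only the Besov statements need comment. We have $B^s_{3,\infty}\subset W^{1,3}$ for $s>1$. A continuous field which is uniformly log-Lipschitz is continuous in time with values in $C^s\subset B^s_{3,\infty}$ for $0<s<1$.
\end{proof}

The next corollary extends the local solvability of the two-point problem in \cite{S1} to the whole identity component, at the price of lower regularity.

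\begin{cor}\label{two}
Let $\xi\in\Dm$ be joined to $e$ by a smooth curve in $\Dm$. For every sufficiently large number $l$, there is a weak geodesic from $e$ to $\xi$ with constant speed $l$ and with the regularity stated in Corollary \ref{ons}.
\end{cor}

\begin{proof}
Let $\eta^0$ be such a curve, let $m(t)$ be its mean velocity, and let $\bar m=\int_0^1m$. Then
$$\bar\eta(t)=\eta^0(t)+\int_0^t(\bar m-m(s))\,ds$$
has the same endpoints and has mean velocity $\bar m$. Apply Theorem \ref{main} with $\nu=0$ and $\cE\equiv l^2$.
\end{proof}

By right invariance, any two isotopic configurations are joined in this way.

\subsection{Lagrangian instability}
In the smooth theory, instability means that nearby geodesics separate, at a rate governed by the Jacobi equation. Just below Lipschitz regularity, even exact knowledge of the past does not determine the motion.

\begin{thm}\label{unstable}
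Let $\nu\ge0$, and let $\bar U$ be a smooth solution of \eqref{EA} on $[0,1]$ with flow $\bar\eta$. Let $\xi_s$ be the flow of a smooth divergence free field $X$ of mean zero, which may depend on time. For every modulus $\varpi$ weaker than Lipschitz and every $\epsilon>0$, there are weak solutions $U^1,U^2$ with the regularity stated in Corollary \ref{ons} such that:
\begin{itemize}
\item[i)] $U^1=U^2$ on $[0,\frac13]$, and $\sup_t\|U^1-\bar U\|_\varpi\le\epsilon$;
\item[ii)] their flows satisfy $\eta^1(1)=\bar\eta(1)$ and $\eta^2(1)=\xi_1\circ\bar\eta(1)$;
\item[iii)] they have the same energy, which is constant if $\nu=0$, and for $s\le t$
$$E(U^i(t))+2\nu\int_s^t\|\nabla U^i\|_{L^2}^2\le E(U^i(s)).$$
\end{itemize}
In particular, in every dimension $n\ge2$, weak solutions of the second grade fluid equation which obey the energy inequality are not unique.
\end{thm}

\begin{proof}
Let $s(t)$ be a smooth function from $[0,1]$ to $[0,1]$ with $s=0$ on $[0,\frac12]$ and $s(1)=1$. Put $\bar\eta^1=\bar\eta$ and $\bar\eta^2(t)=\xi_{s(t)}\circ\bar\eta(t)$.

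The velocity of $\bar\eta^2$ is $\dot sX$ plus the push-forward of $\bar U$ by $\xi_s$. This push-forward has mean $\int T\xi_s\,\bar U=\int\bar U$, since $\xi_s-e$ lifts to a periodic map and $\dv\bar U=0$. So both curves are admissible, and they agree on $[0,\frac12]$.

We may assume $\epsilon\le\frac16$. Apply Theorem \ref{main} to both curves with
$$\cE(t)=\cE_0\exp(-2\nu t/\alpha^2)$$
and $\cE_0$ large. This gives i) and ii). Since $\alpha^2\|\nabla U^i\|_{L^2}^2\le\cE$, we have $\dot\cE\le-2\nu\|\nabla U^i\|^2_{L^2}$, which gives iii).
\end{proof}

\begin{rem}
Let $\nu=0$. As $X\to0$ in $C^\infty$, we have $E_*(\bar\eta^2)\to0$, so the constant $\cE_0$ can be taken as close to $E(\bar U)$ as we wish. The identity
$$E(U^1-\bar U)=\cE_0-E(\bar U)-2\int(U^1-\bar U)\cdot(1-\alpha^2\Delta)\bar U$$
then shows that $U^1$ is also close to $\bar U$ in $H^1$. When $n=2$, smooth solutions are global \cite{S2}. Hence the initial velocities from which two distinct weak geodesics of the same constant speed issue are dense among divergence free fields in $H^1$.
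\end{rem}

\subsection{Examples}
\begin{exam}
Take $\nu=0$, $\bar\eta\equiv e$, and $\cE$ positive and strictly decreasing. Theorem \ref{main} gives a flow which loses energy at every instant although there is no viscosity. Its particles move by at most $\epsilon$, and each returns to its starting point at time $1$. With $\cE$ constant we obtain instead a weak geodesic loop of any prescribed length.
\end{exam}

\begin{exam}
The shear flow $\bar\eta(t)(x^1,x^2)=(x^1+th(x^2),x^2)$ on ${\mathbb T}^2$, studied in \cite{S1}, is a smooth geodesic, so $E_*(\bar\eta)=0$. Every uniform neighborhood of it therefore contains weak geodesics of constant speed with the same endpoints and of every greater length.
\end{exam}

\begin{rem}
Our results concern weak solutions on the flat torus. They do not decide whether the exponential map is onto in the class $H^s$ with $s>\frac n2+1$. Nor do they give regularity in $H^\beta$ with $\beta>1$, where the solutions of \cite{BN} lie, because we take the frequencies arbitrarily large. We do not determine the threshold in that scale.
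\end{rem}

\begin{thebibliography}{BDSV}

\bibitem[A]{A} V.~I. Arnold, \emph{Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits}, Ann. Inst. Fourier \textbf{16} (1966), 319--361.

\bibitem[AFS]{AFS} K. Astala, D. Faraco, and L. Sz\'ekelyhidi, Jr., \emph{Convex integration and the $L^p$ theory of elliptic equations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{7} (2008), 1--50.

\bibitem[BN]{BN} R. Beekie and M. Novack, \emph{Non-conservative solutions of the Euler-$\alpha$ equations}, J. Math. Fluid Mech. \textbf{25} (2023).

\bibitem[BT]{BT} D.~W. Boutros and E.~S. Titi, \emph{Onsager's conjecture for subgrid scale $\alpha$-models of turbulence}, Phys. D \textbf{443} (2023).

\bibitem[Br]{Br} Y. Brenier, \emph{The least action principle and the related concept of generalized flows for incompressible perfect fluids}, J. Amer. Math. Soc. \textbf{2} (1989), 225--255.

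\bibitem[BCK]{BCK} E. Bru\`e, M. Colombo, and A. Kumar, \emph{Sharp nonuniqueness in the transport equation with Sobolev velocity field}, preprint, 2024.

\bibitem[BDIS]{BDIS} T. Buckmaster, C. De Lellis, P. Isett, and L. Sz\'ekelyhidi, Jr., \emph{Anomalous dissipation for $1/5$-H\"older Euler flows}, Ann. of Math. \textbf{182} (2015), 127--172.

\bibitem[BDSV]{BDSV} T. Buckmaster, C. De Lellis, L. Sz\'ekelyhidi, Jr., and V. Vicol, \emph{Onsager's conjecture for admissible weak solutions}, Comm. Pure Appl. Math. \textbf{72} (2019), 229--274.

\bibitem[BV]{BV} T. Buckmaster and V. Vicol, \emph{Nonuniqueness of weak solutions to the Navier--Stokes equation}, Ann. of Math. \textbf{189} (2019), 101--144.

\bibitem[CET]{CET} P. Constantin, W. E, and E.~S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. \textbf{165} (1994), 207--209.

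\bibitem[DS]{DS} C. De Lellis and L. Sz\'ekelyhidi, Jr., \emph{Dissipative continuous Euler flows}, Invent. Math. \textbf{193} (2013), 377--407.

\bibitem[DL]{DL} R.~J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. \textbf{98} (1989), 511--547.

\bibitem[DHM]{DHM} T.~D. Drivas, P. Heslin, and G. Misio\l ek, \emph{Distance geometry and a hydrodynamical Hopf--Rinow criterion}, arXiv:2610.03926.

\bibitem[DF]{DF} J.~E. Dunn and R.~L. Fosdick, \emph{Thermodynamics, stability, and boundedness of fluids of complexity 2 and fluids of second grade}, Arch. Rational Mech. Anal. \textbf{56} (1974), 191--252.

\bibitem[EM]{EM} D.~G. Ebin and J.~E. Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. \textbf{92} (1970), 102--163.

\bibitem[GR]{GR} V. Giri and R.-O. Radu, \emph{The Onsager conjecture in 2D: a Newton--Nash iteration}, Invent. Math. \textbf{238} (2024).

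\bibitem[HMR]{HMR} D.~D. Holm, J.~E. Marsden, and T.~S. Ratiu, \emph{Euler--Poincar\'e models of ideal fluids with nonlinear dispersion}, Phys. Rev. Lett. \textbf{80} (1998), 4173--4176.

\bibitem[I]{I} P. Isett, \emph{A proof of Onsager's conjecture}, Ann. of Math. \textbf{188} (2018), 871--963.

\bibitem[KMS]{KMS} B. Khesin, G. Misio\l ek, and A. Shnirelman, \emph{Geometric hydrodynamics in open problems}, arXiv:2205.01143.

\bibitem[MS]{MS} S. Modena and L. Sz\'ekelyhidi, Jr., \emph{Non-uniqueness for the transport equation with Sobolev vector fields}, Ann. PDE \textbf{4} (2018).

\bibitem[O]{O} L. Onsager, \emph{Statistical hydrodynamics}, Nuovo Cimento (9) \textbf{6}, Suppl. 2 (1949), 279--287.

\bibitem[S1]{S1} S. Shkoller, \emph{Geometry and curvature of diffeomorphism groups with $H^1$ metric and mean hydrodynamics}, J. Funct. Anal. \textbf{160} (1998), 337--365.

\bibitem[S2]{S2} S. Shkoller, \emph{Analysis on groups of diffeomorphisms of manifolds with boundary and the averaged motion of a fluid}, J. Differential Geom. \textbf{55} (2000), 145--191.

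\bibitem[Sh]{Sh} A.~I. Shnirelman, \emph{The geometry of the group of diffeomorphisms and the dynamics of an ideal incompressible fluid}, Mat. Sb. \textbf{128} (1985), 82--109.

\bibitem[T]{T} M.~E. Taylor, \emph{Pseudodifferential Operators}, Princeton University Press, 1981.

\end{thebibliography}

\end{document}
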